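\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\di}{\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\ff}{\mathsf f}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Cubic Dirac equations up to extremality]{Hidden symmetries and global existence for cubic Dirac equations on Kerr--Newman spacetimes, up to and including extremality}
\author{Claude}
\date{Autonomous unpublished manuscript}

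\begin{document}

\begin{abstract}
Small solutions of the massless Dirac equation with a Lorentz covariant cubic nonlinearity are shown to exist globally and to decay outside every Kerr--Newman black hole. Extremal Kerr is included, no symmetry is assumed, and the constants are uniform over the whole family. The charge decays like $\tau^{-1}$ up to logarithms, and this exponent is optimal on extremal Kerr. The proof uses the hidden symmetry of the Dirac operator, both to control derivatives and to build a Morawetz multiplier.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes global existence and decay for small solutions of the massless cubic Dirac system
\begin{equation}\label{eq:Dirac}
\sigma^\mu\nabla_\mu\chi^j=\sum_{k,l,p}\Big(c^j_{klp}\,[\chi^l,\chi^p]+d^j_{klp}\,\overline{[\chi^l,\chi^p]}\Big)\,\cC\chi^k
\end{equation}
outside a Kerr--Newman black hole of any rotation and charge. We normalise the mass to be $1$. The exterior is then $\R\times(r_+,\infty)\times S^2$, with metric
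\[
-\frac{\Delta}{|\varrho|^2}(\di t-a\sin^2\theta\,\di\phi)^2+\frac{|\varrho|^2}{\Delta}\di r^2+|\varrho|^2\di\theta^2+\frac{\sin^2\theta}{|\varrho|^2}\big((r^2+a^2)\di\phi-a\,\di t\big)^2,
\]
where $a^2+e^2\le1$ and
\[
\Delta=r^2-2r+a^2+e^2,\qquad \varrho=r-ia\cos\theta,\qquad r_+=1+\sqrt{1-a^2-e^2}.
\]
The black hole is extremal if $a^2+e^2=1$. Extremal Kerr is the case $|a|=1$.

The unknowns are finitely many electrically neutral Weyl spinors $\chi^j=(\chi^j_+,\chi^j_-)$. We have written $\sigma^\mu=(1,\sigma_1,\sigma_2,\sigma_3)$ for the Pauli matrices in an orthonormal frame, and
\[
[\chi,\chi']=\chi_+\chi'_--\chi_-\chi'_+,\qquad \cC\chi=(\bar\chi_-,-\bar\chi_+).
\]
The coupling constants $c^j_{klp}$, $d^j_{klp}$ are arbitrary complex numbers. A Dirac four-spinor is equivalent to two Weyl spinors, so \eqref{eq:Dirac} contains the massless Soler and Thirring models, as well as the linear equation.

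Linear fields are unstable on extremal horizons \cite{Are15}. On extremal Kerr, non-axisymmetric fields are subject to a stronger, azimuthal instability \cite{CGZ,Gajic}. As Gajic points out in \cite{Gajic}, this lies beyond the methods that handle nonlinear waves on extremal Reissner--Nordstr\"om. It raises the question of whether small solutions of nonlinear field equations on extremal Kerr can be controlled without symmetry. We answer this for \eqref{eq:Dirac}. The azimuthal instability is present, and small solutions are nevertheless global.

The method comes from Andersson and Blue \cite{AB}, who treated the linear wave equation on slowly rotating Kerr. Their idea is to use the hidden symmetry in two ways: as a commutator that replaces the missing rotations, and as an ingredient in the coefficient of a radial multiplier.

\subsection{The hidden symmetry of the Dirac operator}\label{SS:sym}
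Define $x$ by $\di x/\di r=(r^2+a^2)/\Delta$ and $x=0$ at $r=4$, and put
\[
b=\frac{\sqrt\Delta}{r^2+a^2},\qquad \Omega=\frac a{r^2+a^2},\qquad \psi=\Delta^{1/4}\varrho^{1/2}\chi .
\]
Components are taken in Carter's orthonormal frame, whose legs are proportional to $\p_t+\Omega\p_\phi$, $\p_\theta$, $\p_\phi+a\sin^2\theta\,\p_t$ and $\p_r$. The reduction of Chandrasekhar and Page \cite{Cha,Page} (see also \cite{FKSY}) states that
\[
\Delta^{1/4}\varrho^{1/2}\sigma^\mu\nabla_\mu\chi=(|\varrho|b)^{-1}P\psi,
\]
where
\begin{align*}
P&=\p_t+\Omega\p_\phi+\sigma_3\p_x+bA,\\
A&=\sigma_1\Big(\p_\theta+\frac{\cot\theta}2\Big)+\sigma_2\Big(\frac{\p_\phi}{\sin\theta}+a\sin\theta\,\p_t\Big).
\end{align*}
Here $\psi(t,x,\cdot)$ is a spinor field on the unit sphere. The operator $A$ is the Dirac operator of the sphere plus the smooth term $a\sin\theta\,\sigma_2\p_t$. Thus \eqref{eq:Dirac} becomes
\begin{equation}\label{eq:main}
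P\psi=\cN(\psi),\qquad \cN(\psi)^j=\sum_{k,l,p}\Big(c^j_{klp}[\psi^l,\psi^p]+d^j_{klp}\frac\varrho{\bar\varrho}\,\overline{[\psi^l,\psi^p]}\Big)\frac{\cC\psi^k}{r^2+a^2}.
\end{equation}
From now on the index $j$ is suppressed. We identify $\psi_\pm$ with the projections $\frac12(1\pm\sigma_3)\psi$, which are the outgoing and ingoing components.

Both $A$ and the antilinear map $\cC$ anticommute with $\sigma_3$, and they anticommute with each other. Therefore
\[
Y=\cC\sigma_3A
\]
commutes with $\sigma_3$, $A$, $\p_t$, $\p_\phi$, $\p_x$ and real functions of $x$. In particular, it commutes with $P$. This is the hidden symmetry of Carter and McLenaghan \cite{CM}, in the form appropriate to Weyl spinors \cite{ABB}. We measure regularity by
\[
|\psi|_n^2(t,x)=\sum_{j+k\le n}\|\p_t^jY^k\psi(t,x,\cdot)\|_{L^2(S^2)}^2 .
\]

\subsection{Statement of results}
Subsection \ref{SS:regular} introduces a time function $\tau$ whose level sets $\Sigma_\tau$ run from the future horizon to future null infinity. With $z=1/r$, each is a copy of the compact manifold $[0,1/r_+]\times S^2$. That subsection also introduces the \emph{regular field} $\varphi$, given by $\psi_\pm=\alpha_\pm(x)\varphi_\pm$. Up to smooth nonvanishing factors, $\varphi$ consists of the components of $\chi$ in a frame regular at the horizon, and of the conformally rescaled components at null infinity. Let
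\[
F_n(\tau)=\int_0^{1/r_+}|\varphi|_n^2\Big|_{\Sigma_\tau}\di z,\qquad \ell(s)=\log(2+s).
\]
The quantity $F_0$ is comparable to the Dirac charge on $\Sigma_\tau$. It does not degenerate at the horizon.

\begin{theorem}[Global existence and decay]\label{Thm:main}
Fix $N\ge21$ and the coupling constants. There are $\epsilon_0,C>0$ such that the following holds whenever $a^2+e^2\le1$. If $\varphi|_{\Sigma_0}$ is smooth and $\|\varphi\|_{H^{N+1}(\Sigma_0)}=\epsilon\le\epsilon_0$, then \eqref{eq:Dirac} has a unique solution with these data for which $\varphi$ is smooth on $\{\tau\ge0\}$, up to and including the horizon and null infinity. It satisfies
\begin{align*}
F_N(\tau)&\le C\epsilon^2,& F_{N-5}(\tau)&\le C\epsilon^2(1+\tau)^{-1}\ell(\tau)^8,\\
\sup_{\Sigma_\tau}|\varphi|&\le C\epsilon\,\ell(\tau)^9,& \sup_{\Sigma_\tau}|\psi|&\le C\epsilon(1+\tau)^{-1/2}\ell(\tau)^8 .
\end{align*}
\end{theorem}

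The data need not vanish near the horizon. The main linear ingredient is the following.

\begin{theorem}[Morawetz estimate]\label{Thm:Mor}
For each $n\ge0$ there is $C>0$ such that, if $a^2+e^2\le1$ and $\psi$ is a smooth solution of $P\psi=0$ with compactly supported data on $\{t=0\}$, then for every bounded interval $I$
\[
\sup_{x\in\R}\int_I|\psi|_n^2(t,x)\,\di t\le C\ell(|I|)^2\int_\R|\psi|_{n+1}^2(0,x)\,\di x .
\]
\end{theorem}

The powers of $\tau$ in the bounds for $F_{N-5}$ and $\varphi$ cannot be improved.

\begin{theorem}[Azimuthal instability]\label{Thm:sharp}
On extremal Kerr, there is a solution of the linear equation $P\psi=0$, with $\varphi$ smooth on $\{\tau\ge0\}$, such that $\int_0^\infty F_0(\tau)\,\di\tau=\infty$ and $\sup_{\Sigma_\tau}|\varphi|$ is not $O(\tau^{-\gamma})$ for any $\gamma>0$.
\end{theorem}

\begin{remark}
We do not claim that the logarithms, the number of derivatives, or the pointwise rate at fixed $r$ are optimal. The background is fixed, and we do not treat a mass term or a coupling to the electromagnetic field.
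\end{remark}

\subsection{Earlier work}
For linear Dirac fields on subextremal Kerr, asymptotic completeness is due to H\"afner and Nicolas \cite{HN}. Sharp decay was proved by Ma and Zhang \cite{MZ} on Schwarzschild and by Millet \cite{Millet} on subextremal Kerr. Nonlinear Dirac equations on Schwarzschild were studied by Bachelot-Motet \cite{BM} and Hong \cite{Hong}, and Tresoldi \cite{Tres} treats the Einstein--massless Dirac system in spherical symmetry. For Minkowski space, see \cite{BC} and the references there.

On extremal Kerr, Aretakis \cite{Are12} proved decay for axisymmetric scalar waves, and he found nonlinear wave equations whose small solutions blow up \cite{Are13}. Outside axisymmetry, there is mode stability for all spins \cite{TdC}, and there are conditional asymptotics for scalar azimuthal modes \cite{Gajic}. Fang, Giorgi and Wan \cite{FGW} proved decay for linear scalar waves without symmetry on extremal Kerr--Newman when $|a|\ll1$. Small-data global existence is known for semilinear waves on the non-rotating extremal black hole \cite{AAG}. The behaviour in Theorem \ref{Thm:sharp} is the spin-$\frac12$ counterpart of the predictions of \cite{CGZ,GZ}.

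We know of no published global existence theorem for a nonlinear Dirac equation on a rotating black hole. Nor do we know of a published decay estimate for linear Dirac fields on extremal Kerr.

The multiplier of \cite{AB} is polynomial in the symmetry operators, and He and Klainerman \cite{HK} have extended that construction to $|a|\le0.75$. Ours is not polynomial. We define it through the spectral variables of the symmetry operators, as is done for scalar waves in \cite{DR,TT,DRSR}. The rest of the argument takes place in physical space.

\subsection{A monotone quantity for null geodesics}
A null geodesic with energy $\omega$, axial angular momentum $m$ and Carter constant $\lambda^2$ satisfies
\[
|\varrho|^4\dot r^2=\Delta(\kappa^2-\lambda^2),\qquad \kappa=\frac{\omega(r^2+a^2)-am}{\sqrt\Delta}.
\]
It is classical that trapped null geodesics are unstable. We need this fact in the following global form.

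\begin{lemma}\label{Lem:shape}
Let $a^2+e^2\le1$ and $\omega,m\in\R$. There is $r_0\in[r_+,\infty]$ such that $|\kappa|$ is nonincreasing on $(r_+,r_0)$ and nondecreasing on $(r_0,\infty)$.
\end{lemma}
\begin{proof}
Differentiation gives
\[
\p_r\Big(\frac\Delta r\p_r\kappa\Big)=\mathcal V\kappa,\qquad \mathcal V=\frac{r(r-1)^2-\Delta}{r^2\Delta}.
\]
Since $r>1$ and $\Delta\le(r-1)^2$, we have $\mathcal V>0$. Hence $r^{-1}\Delta\kappa\,\p_r\kappa$ has derivative $r^{-1}\Delta(\p_r\kappa)^2+\mathcal V\kappa^2\ge0$, so it can only change sign from negative to positive.
\end{proof}

For $\lambda>0$, put $\rho=(|\kappa|-\lambda)/(|\kappa|+\lambda)$. By the lemma, the bounded quantity $\operatorname{sgn}((r-r_0)\dot r)\sqrt\rho$ is nondecreasing along the geodesic. It is a radial momentum, multiplied by a weight that depends on the constants of motion. The analogue for the Dirac equation turns out to be exactly monotone, with no lower-order terms.

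\subsection{Strategy of proof}
The Dirac charge is positive and conserved by the linear equation, so superradiance plays no role. Three difficulties remain.
\begin{enumerate}
\item \emph{Trapping reaches the horizon.} On extremal Kerr, $r_0$ can be arbitrarily close to $r_+$.
\item \emph{There is no red-shift.} In the extremal case $b\sim|x|^{-1}$ as $x\to-\infty$, so the coupling between $\psi_+$ and $\psi_-$ is not integrable.
\item \emph{The nonlinearity is not weak at the horizon.} Its coefficient in \eqref{eq:main} does not decay as $x\to-\infty$, and by Theorem \ref{Thm:sharp} neither does $\varphi$ at any polynomial rate in $\tau$.
\end{enumerate}

For the first, we use the multiplier suggested by Lemma \ref{Lem:shape} on time intervals of finite length $L$. Since $b$ has integral $O(\log L)$ over intervals of length $L$, only logarithms are lost, wherever $r_0$ lies.

For the second, let $K$ be the Killing generator of the horizon. We show that $K\psi_+$ decays in $x$, because it essentially solves a transport equation with an integrable source. We then write $\psi$ as an average along the flow of $K$ plus a $K$-derivative. This takes the place of the weighted hierarchy of \cite{DRp}.

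For the third, we use the fact that Lorentz covariance pairs each outgoing factor with an ingoing one. The norms $|\cdot|_n$ control all angular derivatives, so the problem becomes essentially $(1+1)$-dimensional. We can then use the mixed norms in null coordinates that are familiar from the one-dimensional Thirring model \cite{Candy}.

Section \ref{S:prelim} sets up the norms and the basic identities. Section \ref{S:Mor} proves Theorem \ref{Thm:Mor}, Section \ref{S:global} proves Theorem \ref{Thm:main}, and the appendix proves Theorem \ref{Thm:sharp}.

\section{Notation and preliminaries}\label{S:prelim}

Constants implicit in $\lesssim$ and $\eqsim$ depend only on the number of derivatives and on the coupling constants. In particular, they are independent of $a$ and $e$. Primes on functions of $x$ denote $\p_x$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(S^2)$.

\subsection{The radial weights}
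Let $\Omega_H=\Omega|_{r=r_+}$.

\begin{lemma}\label{Lem:weights}
We have $b\le\frac14$ and $b\lesssim(1+|x|)^{-1}$. For $x\le0$,
\[
\sup_{(-\infty,x]}b+|\Omega-\Omega_H|+\int_{-\infty}^x\big(|b'|+b^2+|\Omega'|\big)\lesssim b(x).
\]
The same holds for $x\ge0$, with $[x,\infty)$ in place of $(-\infty,x]$ and $0$ in place of $\Omega_H$.
\end{lemma}
\begin{proof}
First, $b\le(r-1)/r^2\le\frac14$ and $b^2\di x=\di r/(r^2+a^2)$. For $r\ge4$ we have $1+x\eqsim r\eqsim b^{-1}$, and the claims follow. For $r\le4$ we have $b\eqsim\sqrt\Delta$ and $\p_r\sqrt\Delta\ge1$. Hence $r-r_+\le\sqrt\Delta$, the variation of $b$ on $(r_+,r)$ is $O(\sqrt\Delta)$, and
\[
|x|\lesssim\int_0^\infty\big(\sqrt{\Delta(r)}+s\big)^{-2}\di s=\Delta(r)^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Time functions and the regular field}\label{SS:regular}
Fix a smooth, odd, nondecreasing function $\varsigma$ with $\varsigma(x)=1$ for $x\ge1$. Define $h$ and $H$ by $h(0)=H(0)=0$, $h'=\sqrt{1-4b^2}$ and $H'=\varsigma h'$, and set
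\[
u=t-h(x),\qquad v=t+h(x),\qquad \tau=t-H(x).
\]
Then $h'\ge\sqrt3/2$, $0\le1-h'\le4b^2$, $\tau\le t$, and
\[
\min(u,v)\le\tau\le\min(u,v)+1 .
\]
For $S\ge0$, let $D_S=\{u\ge S,\ v\ge S\}$. The set $D_0\cap\{t\le T\}$ is compact and is contained in $\{|x|\le\frac32T\}$.

Let
\[
\beta=b\,(1-H'^2)^{-1/2},\qquad \alpha_\pm^2=\beta(1\pm H'),\qquad \psi_\pm=\alpha_\pm\varphi_\pm .
\]
Then $1\lesssim\beta\le\frac12$, $\beta=\frac12$ for $|x|\ge1$, and $\alpha_+\alpha_-=b$. For $x\le0$ we have $\alpha_+\eqsim b$ and $\alpha_-\eqsim1$. For $x\ge0$ the roles are reversed.

Use the coordinates $\tau$, $z=1/r$, $\theta$ and $\phi-\int_0^xH'\Omega$. These differ by smooth changes from ingoing Kerr coordinates at the horizon and from outgoing ones at infinity. Multiplying the $\pm$ component of \eqref{eq:main} by $\alpha_\pm/b^2$ gives
\begin{equation}\label{eq:regular}
\beta^{-1}(\p_\tau+\Omega\p_\phi)\varphi-(1+a^2z^2)\sigma_3\big(\alpha^2\p_z+\tfrac12\p_z(\alpha^2)\big)\varphi+A\varphi=\cN(\varphi),
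\end{equation}
where $\alpha^2=\operatorname{diag}(\alpha_+^2,\alpha_-^2)$.

The coefficients of \eqref{eq:regular} are smooth on $0\le z\le1/r_+$, uniformly in $a$ and $e$. The coefficient of $\p_\tau$ is $\beta^{-1}+a\sin\theta\,\sigma_2\ge1$. At each boundary the flux is outward, so no boundary conditions are needed. The standard theory of semilinear symmetric hyperbolic systems \cite[Chapter 16]{Taylor} therefore applies. Smooth data give a unique smooth solution on a maximal interval $0\le\tau<\tau_*$, and $\varphi$ is unbounded if $\tau_*<\infty$. If $\epsilon=\|\varphi\|_{H^{N+1}(\Sigma_0)}$ is small, then $\tau_*>3$ and $\|\varphi\|_{H^{N+1}(\Sigma_\tau)}\lesssim\epsilon$ for $\tau\le3$.

\subsection{Norms}
\begin{lemma}\label{Lem:norms}
We have $|\psi|_n\eqsim\sum_{j\le n}\|\p_t^j\psi\|_{H^{n-j}(S^2)}$.
\end{lemma}
\begin{proof}
The upper bound is clear. Since $|Y\psi|=|A\psi|$ pointwise and $A$ commutes with $Y$, we have $|A\psi|_k\le|\psi|_{k+1}$. Ellipticity of the Dirac operator of the sphere gives
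\[
\|\psi\|_{H^{k+1}}\lesssim\|A\psi\|_{H^k}+\|\p_t\psi\|_{H^k}+\|\psi\|_{L^2},
\]
and the lower bound follows by induction on $k$.
\end{proof}

In mixed norms, the variable on the right is integrated first. Define
\begin{align*}
\|\psi\|_{E_n}&=\big\||\psi_+|_n\big\|_{L^\infty_vL^2_u}+\big\||\psi_-|_n\big\|_{L^\infty_uL^2_v},&
\|\psi\|_{LE_n}&=\big\||\psi|_n\big\|_{L^\infty_xL^2_t},\\
\|f\|_{E^*_n}&=\big\||f_+|_n\big\|_{L^1_vL^2_u}+\big\||f_-|_n\big\|_{L^1_uL^2_v},&
\|f\|_{LE^*_n}&=\big\||f|_n\big\|_{L^1_xL^2_t},\\
\|\psi\|_{X_n}&=\big\||\psi_+|_n\big\|_{L^2_uL^\infty_v}+\big\||\psi_-|_n\big\|_{L^2_vL^\infty_u},&
Q_n(t)&=\int_\R|\psi|_n^2\,\di x .
\end{align*}
Note that $\di u\,\di v\eqsim\di t\,\di x$ and $\|\psi\|_{LE_n}\lesssim\|\psi\|_{X_n}$. We write $E_n(B)$, and so on, when the integrals and suprema are restricted to a region $B$.

\subsection{The charge and transport estimates}
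Let $G=1+ab\sin\theta\,\sigma_2$, the coefficient of $\p_t$ in $P$. The other angular terms are skew-adjoint, so
\begin{equation}\label{eq:charge}
\p_t\langle G\psi,\psi\rangle+\p_x\langle\sigma_3\psi,\psi\rangle=2\Re\langle P\psi,\psi\rangle .
\end{equation}
If $|\eta'|\le h'$, then $1-\eta'^2\ge4b^2$. The flux density through a level set of $t+\eta(x)$ therefore satisfies
\begin{equation}\label{eq:flux}
\langle(G+\eta'\sigma_3)\psi,\psi\rangle\eqsim(1+\eta')|\psi_+|_0^2+(1-\eta')|\psi_-|_0^2 .
\end{equation}
This applies to $t$, $u$, $v$ and $\tau$. The fluxes of the $\p_t^jY^k\psi$, $j+k\le n$, through $\Sigma_\tau$ add up to a quantity comparable to
\begin{equation}\label{eq:Fn}
F_n\eqsim\int_\R b^2|\varphi|_n^2\,\di x\eqsim\int_{x\le0}|\psi_+|_n^2\,\di x+\int_{x\ge0}|\psi_-|_n^2\,\di x+\int_\R b^2|\psi|_n^2\,\di x .
\end{equation}

For smooth $f$ supported in $D_0$, let $\cG f$ be the solution of $P\psi=f$ that vanishes for $t<0$. It is smooth, and by \eqref{eq:charge} and \eqref{eq:flux} it is supported in $D_0$.

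\begin{lemma}\label{Lem:charge}
If $\psi=\cG f$, then
\[
\|\psi\|_{E_n}^2+\sup_tQ_n(t)+\sup_\tau F_n(\tau)\lesssim\|f\|_{E_n^*}^2 .
\]
If $f=0$ for $\tau>S$, then $\|\psi\|^2_{E_n(D_S)}+\sup_{\tau\ge S}F_n(\tau)\lesssim F_n(S)$.
\end{lemma}
\begin{proof}
By commutation we may take $n=0$. Integrate \eqref{eq:charge} over the part of $\{t\le t_1\}$ in the past of a level set of $t$, $u$, $v$ or $\tau$. All boundary terms are nonnegative, and the bulk term is at most $C\|f\|_{E_0^*}\|\psi\|_{E_0(t\le t_1)}$. Take suprema, absorb, and let $t_1\to\infty$. For the second claim, intersect the regions with $\{\tau\ge S\}$, which contains $D_S$.
\end{proof}

We split $P=P_0+P_1$, with
\[
P_0=h'\p_t+\Omega\p_\phi+\sigma_3\p_x,\qquad P_1=bA+(1-h')\p_t .
\]
The operator $P_0$ commutes with $\p_t$ and $Y$. It transports $\psi_+$ along the level sets of $u$ and $\psi_-$ along those of $v$. Since $\Omega\p_\phi$ is skew-adjoint,
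\begin{equation}\label{eq:transport}
\big|\p_v|\psi_+|_n\big|\lesssim|(P_0\psi)_+|_n,\qquad |(P_1\psi)_+|_n\lesssim b|\psi_-|_{n+1}+b^2|\psi_+|_{n+1}.
\end{equation}
The same holds with $+\leftrightarrow-$ and $u\leftrightarrow v$. By Minkowski's inequality, if $\psi$ is supported in $D_0$, then
\begin{equation}\label{eq:transportX}
\|\psi\|_{X_n}\lesssim\|g_1\|_{E_n^*}+\|g_2\|_{LE_n^*}\qquad\text{whenever }P_0\psi=g_1+g_2 .
\end{equation}

\section{The Morawetz estimate}\label{S:Mor}

\subsection{The radial multiplier}\label{SS:radial}
Consider fields proportional to $e^{-i\omega t+im\phi}$, with $\omega\in\R$ and $m\in\mathbb Z+\frac12$. On these, $A$ is skew-adjoint with compact resolvent. Its kernel is trivial, because the components of a null vector would be multiples of $(\sin\theta)^{-1/2}\tan^{\pm m}(\theta/2)e^{\pm a\omega\cos\theta}$, and these are not square integrable. So there is an orthonormal basis consisting of pairs $\mathbf e_\pm$ with
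\[
\sigma_3\mathbf e_\pm=\pm\mathbf e_\pm,\qquad A\mathbf e_\pm=\pm\lambda\mathbf e_\mp,\qquad\lambda>0 .
\]
Let $R_\pm$ and $\ff_\pm$ be the coefficients of $\psi$ and $P\psi$ along one pair. With $k=\omega-m\Omega$ and $\mu=\lambda b$,
\begin{equation}\label{eq:ODE}
R_+'=ikR_++\mu R_-+\ff_+,\qquad R_-'=-ikR_-+\mu R_+-\ff_- .
\end{equation}
The unitary substitution $y_1=(R_++iR_-)/\sqrt2$, $y_2=(iR_++R_-)/\sqrt2$ gives
\[
y_1'=(\mu+k)y_2+O(|\ff|),\qquad y_2'=(\mu-k)y_1+O(|\ff|).
\]
Observe that $q=k/\mu$ equals $\kappa/\lambda$, with $\kappa$ as in Lemma \ref{Lem:shape}.

We use two currents. Where $q>0$, the first is
\begin{equation}\label{eq:J}
J=|y_2|^2+\rho|y_1|^2,\quad\rho=\frac{q-1}{q+1},\qquad J'=\rho'|y_1|^2+O(|\ff||R|).
\end{equation}
If $\ff=0$, then $J=(k+\mu)^{-1}\Im(\bar R\cdot\sigma_3R')$. So $J$ is the flux for the multiplier $(k+\mu)^{-1}\p_x$, whose coefficient is a function of $x$ and the symmetry operators. It is also the function used in the Sonin--P\'olya theorem \cite[\S7.31]{Szego}. The second current is $p=\Re(\bar y_1y_2)=\Re(\bar R_+R_-)$, for which
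\begin{equation}\label{eq:p}
\begin{aligned}
p'&=(\mu+k)|y_2|^2+(\mu-k)|y_1|^2+O(|\ff||R|),\\
(|R|^2)'&=4\mu p+O(|\ff||R|).
\end{aligned}
\end{equation}

\begin{lemma}\label{Lem:ODE}
If $L\ge1$ and $R\in C^1_c(\R)$ solves \eqref{eq:ODE}, then
\[
\sup_x|R|^2\lesssim(1+\lambda^2)\,\ell(L)^2\,\cR,\qquad \cR=\int_\R\big(|\ff||R|+L^{-1}|R|^2\big)\di x,
\]
uniformly in $\omega$, $m$ and $\lambda$.
\end{lemma}
\begin{proof}
\step{Step 1: The allowed region.}
Suppose that $q(x)\ge1$. By Lemma \ref{Lem:shape}, either $q$ is nondecreasing on $[x,\infty)$, or it is nonincreasing on $(-\infty,x]$. Integrating \eqref{eq:J} over that half-line gives $J(x)\lesssim\cR$. Since $\rho(x)\ge0$, it follows that $|y_2(x)|^2\lesssim\cR$. Exchanging $y_1$ and $y_2$ reverses the sign of $k$, so $|y_1(x)|^2\lesssim\cR$ if $q(x)\le-1$. Thus
\[
|p|\lesssim\cR^{1/2}|R|\qquad\text{where }|q|\ge1 .
\]

\step{Step 2: The forbidden region.}
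Fix $x_0$. There are $x_1\in[x_0-L,x_0]$ and $x_2\in[x_0,x_0+L]$ at which $|R|^2\le\cR$. Let $\bar m=\max_{[x_1,x_2]}|R|$. Where $|q|<1$, \eqref{eq:p} gives $p'\ge-C|\ff||R|$. So on each component of $[x_1,x_2]\cap\{|q|<1\}$, the function $p$ lies between its endpoint values, up to an error $O(\cR)$. Each endpoint is $x_1$, $x_2$, or a point where $|q|=1$. Together with Step 1, this gives
\[
|p|\lesssim\cR^{1/2}\bar m+\cR\qquad\text{on }[x_1,x_2].
\]

\step{Step 3: Integration.}
By Lemma \ref{Lem:weights}, $\int_{x_1}^{x_2}\mu\lesssim\lambda\ell(L)$. Integrating the second identity in \eqref{eq:p} from $x_1$ yields
\[
\bar m^2\lesssim\cR+\lambda\ell(L)\big(\cR^{1/2}\bar m+\cR\big).
\]
Hence $|R(x_0)|^2\le\bar m^2\lesssim(1+\lambda^2)\ell(L)^2\cR$.
\end{proof}

\subsection{Summing over the spectrum}
Let $\psi$ be smooth and compactly supported, and let $P\psi=g_1+g_2$ with $g_1,g_2$ of the same kind. Take the Fourier transform in $t$, apply Lemma \ref{Lem:ODE} to each pair $\mathbf e_\pm$, sum, and integrate in $\omega$. The factor $1+\lambda^2$ corresponds to the operator $1-A^2$. In the term containing $g_1$ we place it entirely on $g_1$, and in the other terms we share it equally between the two factors. The Cauchy--Schwarz inequality and Plancherel's theorem give
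\begin{equation}\label{eq:apriori}
\|\psi\|_{LE_0}^2\lesssim\ell(L)^2\Big(\|g_1\|_{LE_2^*}\|\psi\|_{LE_0}+\iint\big(L|g_2|_1^2+L^{-1}|\psi|_1^2\big)\di t\,\di x\Big).
\end{equation}

\begin{proposition}\label{Prop:LE}
Let $L\ge1$, and let $g$ be smooth and supported in $D_0\cap\{t\le L\}$. Then $\psi=\cG g$ satisfies
\[
\sup_x\sup_{|I|\le L}\big\||\psi|_n(\cdot,x)\big\|_{L^2(I)}\lesssim\ell(L)^2\|g\|_{LE_{n+2}^*},
\]
where the second supremum is over all time intervals $I$ of length at most $L$.
\end{proposition}
\begin{proof}[Proof of Proposition \ref{Prop:LE} and Theorem \ref{Thm:Mor}]
By commutation we may take $n=0$. In the setting of Theorem \ref{Thm:Mor}, put $g=0$ and $L=\max(1,|I|)$. Let $\cM$ be the left side of the claimed estimate. It is finite, since $\psi$ is bounded in $H^1$ on the slices of constant $t$.

Given $I$ of length $L$, let $\zeta(t)$ be a cutoff at scale $L$ that equals $1$ on $I$ and is supported in an interval $I^*$ of length $3L$. Apply \eqref{eq:apriori} to $\zeta\psi$, with $g_1=\zeta g$ and $g_2=\dot\zeta G\psi$. This gives
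\begin{equation}\label{eq:M}
\cM^2\lesssim\ell(L)^2\Big(\|g\|_{LE_2^*}\cM+\sup_IL^{-1}\int_{I^*}Q_1\,\di t\Big).
\end{equation}
If $P\psi=0$, then $Q_1(t)\eqsim Q_1(0)$ by \eqref{eq:charge}, and Theorem \ref{Thm:Mor} follows.

For the proposition, let $\tilde\zeta\ge0$ be a cutoff at scale $L$ that equals $1$ on $I^*$, and put $\vartheta(t)=L^{-1}\int_t^\infty\tilde\zeta$. Apply \eqref{eq:charge} to $\psi$, $\p_t\psi$ and $Y\psi$, multiply by $\vartheta$, and integrate. Since $\Re\langle Yg,Y\psi\rangle=\Re\langle Ag,A\psi\rangle$,
\[
L^{-1}\int_{I^*}Q_1\,\di t\lesssim\sum_{Z\in\{1,\p_t,A\}}\Big|\iint\vartheta\,\langle Zg,Z\psi\rangle\,\di t\,\di x\Big|\lesssim\|g\|_{LE_2^*}\cM .
\]
In the last step we integrated $Z$ by parts and used that $g$ is supported in a time interval of length $L$. Now \eqref{eq:M} gives the result.
\end{proof}

\subsection{Control along characteristics}
\begin{lemma}\label{Lem:X}
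If $L\ge1$ and $\psi$ is smooth and supported in $D_0\cap\{t\le L\}$, then
\[
\|\psi\|_{X_n}\lesssim\ell(L)^4\|P\psi\|_{E^*_{n+4}} .
\]
\end{lemma}
\begin{proof}
Normalise so that $\|P\psi\|_{E^*_{n+4}}=1$. Let $w$ be the solution of $P_0w=P\psi$ supported in $D_0$. By \eqref{eq:transportX}, $\|w\|_{LE_{n+4}}\lesssim1$. Let $\zeta(t)$ be a cutoff at scale $L$ that equals $1$ for $t\le L$ and $0$ for $t\ge2L$. Then
\[
P(\psi-\zeta w)=-\zeta P_1w-\dot\zeta Gw .
\]
The right side is supported in $|x|\le3L$, and $\int_{|x|\le3L}(b+L^{-1})\lesssim\ell(L)$. So its $LE^*_{n+3}$ norm is $O(\ell(L))$. Proposition \ref{Prop:LE} gives $\|\psi\|_{LE_{n+1}}\lesssim\ell(L)^3$, and therefore $\|P_1\psi\|_{LE_n^*}\lesssim\ell(L)^4$. Apply \eqref{eq:transportX} to $P_0\psi=P\psi-P_1\psi$.
\end{proof}

\section{The global existence argument}\label{S:global}

\subsection{Decay of the charge}
\begin{lemma}\label{Lem:decay}
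Let $T\ge1$ and $S\ge4T$, and let $f$ be smooth and supported in $D_0\cap\{t\le T\}$. Then $\psi=\cG f$ satisfies
\[
F_n(S)\lesssim\frac TS\,\ell(S)^5\|f\|^2_{E^*_{n+4}} .
\]
\end{lemma}
\begin{proof}
Normalise so that $\|f\|_{E^*_{n+4}}=1$, and write $\ell=\ell(S)$.

\step{Step 1: Reduction to an integrated estimate.}
Let $\zeta(t)$ be a cutoff at scale $T$ that vanishes for $t\le T$ and equals $1$ for $t\ge2T$. Replace $\psi$ by $\zeta\psi$, which does not change it for $\tau\ge2T$. Now $\psi=\cG g$, where $g$ is supported in $T\le t\le2T$, $|x|\le3T$. Lemma \ref{Lem:charge} gives $\iint|g|_{n+4}^2\lesssim T^{-1}$, so
\begin{equation}\label{eq:g}
\|g\|_{LE_{n+4}^*}\lesssim1,\qquad\iint|g|_{n+4}\,\di t\,\di x\lesssim T^{1/2}.
\end{equation}
By the second part of Lemma \ref{Lem:charge}, $SF_n(S)\lesssim\int_{S/2}^SF_n\,\di\tau$. It therefore suffices to bound this integral by $CT\ell^5$.

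For $w$ supported in $D_0$, let $[w]_n(x)$ be the $L^2_t$ norm of $|w|_n(\cdot,x)$ over $\{0\le\tau\le S\}$. Proposition \ref{Prop:LE} gives $[\psi]_n(x)\lesssim\ell^2$ for all $x$. So in \eqref{eq:Fn}, the last term and the region $|x|\le4T$ contribute $O(T\ell^4)$ to the integral. It remains to prove that
\begin{equation}\label{eq:goal}
[\psi_+]_n(x)^2\lesssim T\ell^4\min\big(|x|^{-1},S|x|^{-2}\big)\qquad\text{for }x\le-4T,
\end{equation}
and the same bound for $\psi_-$ when $x\ge4T$.

\step{Step 2: A derivative along the horizon generator decays in $x$.}
Let $K=\p_t+\Omega_H\p_\phi$ and $\p_\pm=\p_t+\Omega\p_\phi\pm\p_x$. Suppose that $w$ is smooth, is supported in $D_0$, and solves $Pw=0$ for $x\le-4T$. In that region $\p_\pm w_\pm=-bAw_\mp$. Since $[\p_+,\p_-]=2\Omega'\p_\phi$,
\[
\p_+(\p_-w_+)=b'Aw_-+b^2A^2w_++2\Omega'\p_\phi w_+ .
\]
Followed into the past, a line $t-x=\text{const}$ moves towards $x=-\infty$ and leaves $D_0$, and $\tau$ decreases along it. Integrating along these lines and using Lemma \ref{Lem:weights}, we obtain
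\[
[\p_-w_+]_n(x)\lesssim b(x)\sup_{x'}[w]_{n+2}(x').
\]
Moreover, $2Kw_+=\p_-w_+-bAw_--2(\Omega-\Omega_H)\p_\phi w_+$. Hence
\begin{equation}\label{eq:K}
[Kw_+]_n(x)\lesssim|x|^{-1}\sup_{x'}[w]_{n+2}(x')\qquad\text{for }x\le-4T.
\end{equation}

\step{Step 3: Averaging along the flow of $K$.}
Fix $x\le-4T$ and put $L=\min(|x|,4S)$. For a function $\nu$ on $[0,\infty)$, write $\nu*\psi=\int_0^\infty\nu(s)e^{-sK}\psi\,\di s$. This operation commutes with $P$, $\p_t$ and $Y$, and it does not enlarge supports in $x$. Take
\[
\nu=\frac2L\mathbf 1_{[L/2,L]},\qquad \tilde\nu(s)=\int_s^\infty\nu .
\]
Integration by parts in $s$ gives $\psi=\nu*\psi+K(\tilde\nu*\psi)$.

We have $\|\nu\|_{L^2}\lesssim L^{-1/2}$ and $\|\tilde\nu\|_{L^2}\le L^{1/2}$. The sources $\nu*g$ and $\tilde\nu*g$ are supported in $t\le5S$. By Young's inequality, \eqref{eq:g} and Proposition \ref{Prop:LE},
\[
\sup_{x'}[\nu*\psi]_n(x')\lesssim\ell^2(T/L)^{1/2},\qquad \sup_{x'}[\tilde\nu*\psi]_{n+2}(x')\lesssim\ell^2(TL)^{1/2}.
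\]
If $L=4S$, then $\nu*\psi$ vanishes for $\tau\le S$. These bounds and \eqref{eq:K}, applied to $w=\tilde\nu*\psi$, give \eqref{eq:goal}.

For $x\ge4T$, exchange $+$ and $-$ and use $K=\p_t$.
\end{proof}

\subsection{Estimates in dyadic boxes}
From here on, $T,U,V$ range over $\{1,2,4,\dots\}$. Let $I_1=[0,2]$ and $I_T=[T,2T]$ for $T\ge2$, and let $B_{UV}=\{u\in I_U,\ v\in I_V\}$. On $B_{UV}$ we have $1+t\eqsim\max(U,V)$. Set $n_0=N-9$. For smooth $f$ supported in $D_0$, define
\[
\|f\|_\cZ=\|f\|_{E_N^*}+\sup_TT^{1/2}\|f\|_{E^*_{N-1}(t\in I_T)} .
\]

\begin{proposition}\label{Prop:linear}
If $\|f\|_\cZ\le1$, then $\psi=\cG f$ satisfies, for all $S\ge0$ and all $U,V$,
\begin{align}
\|\psi\|_{E_N}+F_N(S)^{1/2}&\lesssim1,\label{eq:a}\\
\|\psi\|_{E_{N-5}(D_S)}+F_{N-5}(S)^{1/2}&\lesssim(1+S)^{-1/2}\ell(S)^4,\label{eq:b}\\
\big\||\psi_+|_{N-1}\big\|_{L^\infty_v(I_V)L^2_u(I_U)}&\lesssim\min(1,V/U)^{1/2},\label{eq:c}\\
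\big\||\psi_+|_{n_0}\big\|_{L^2_u(I_U)L^\infty_v([0,2V])}&\lesssim U^{-1/2}\ell(\min(U,V))^8.\label{eq:d}
\end{align}
The last two also hold for $\psi_-$, with $(u,U)$ and $(v,V)$ exchanged. In particular, $\|\psi\|_{X_{n_0}}\lesssim1$.
\end{proposition}
\begin{proof}
\step{Step 1: The charge.}
Estimate \eqref{eq:a} is Lemma \ref{Lem:charge}. For \eqref{eq:b}, use a smooth dyadic partition of unity in $t$ to write $f=\sum_Tf_T$, where $f_T$ is supported in $t\le4T$ and $\|f_T\|_{E^*_{N-1}}\lesssim T^{-1/2}$. By Lemma \ref{Lem:charge}, the terms with $T>S/16$ contribute $O((1+S)^{-1/2})$ in total. There are $O(\ell(S))$ other terms. By Lemma \ref{Lem:decay} and the second part of Lemma \ref{Lem:charge}, each contributes $O(S^{-1/2}\ell(S)^{5/2})$.

\step{Step 2: Boxes on the diagonal.}
Suppose that $U/2\le V\le2U$. Let $\zeta(u,v)$ be a cutoff at scale $U$ that equals $1$ on $B_{UV}$ and is supported in a box $B^*$ with sides $O(U)$. When $U\ge4$, we choose $B^*\subset D_{U/4}$. Since $|[P,\zeta]\psi|_n\lesssim U^{-1}|\psi|_n$, the Cauchy--Schwarz inequality, \eqref{eq:a} and \eqref{eq:b} give
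\[
\|P(\zeta\psi)\|_{E^*_{N-5}}\lesssim U^{-1/2}+\|\psi\|_{E_{N-5}(B^*)}\lesssim U^{-1/2}\ell(U)^4 .
\]
Lemma \ref{Lem:X}, applied to $\zeta\psi$, yields
\begin{equation}\label{eq:diag}
\|\psi\|_{X_{n_0}(B_{UV})}\lesssim U^{-1/2}\ell(U)^8 .
\end{equation}

\step{Step 3: Boxes off the diagonal.}
Suppose that $V\le U/4$ or $V\ge4U$, and put $T=\max(U,V)$ and $W=\min(U,V)$. On $B_{UV}$ we have $|x|\gtrsim T$, so $b\lesssim T^{-1}$. By \eqref{eq:transport} and the Cauchy--Schwarz inequality,
\[
\big\||(P_1\psi)_+|_n\big\|_{L^2_u(I_U)L^1_v(I_V)}\lesssim(W/T)^{1/2}\|\psi\|_{E_{n+1}(B_{UV})} .
\]
By \eqref{eq:a} and \eqref{eq:b}, the right side is $O((W/T)^{1/2})$ for $n=N-1$ and $O(T^{-1/2}\ell(W)^4)$ for $n=n_0$.

For $V\le U/4$, integrate the first inequality of \eqref{eq:transport} from $v=0$, with $P_0\psi=f-P_1\psi$. The source $f$ contributes $O(U^{-1/2})$ in total, since $t\eqsim U$ on the whole region of integration. Summing the bounds for $P_1\psi$ over the boxes $B_{UV'}$ with $V'\le V$ gives \eqref{eq:c} and \eqref{eq:d} in this range.

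For $V\ge U/2$, estimate \eqref{eq:c} follows from \eqref{eq:a}. To obtain \eqref{eq:d}, use \eqref{eq:diag} on the diagonal boxes and then integrate onwards from $v=4U$. The boxes with $V'\ge4U$ contribute $\sum_{V'}V'^{-1/2}\ell(U)^4\lesssim U^{-1/2}\ell(U)^4$, including the source.

The argument for $\psi_-$ is the same. The last assertion follows by letting $V\to\infty$ in \eqref{eq:d} and summing the squares over $U$.
\end{proof}

\subsection{The nonlinearity}
Let $\cN(\cdot,\cdot,\cdot)$ be the real trilinear form obtained from \eqref{eq:main} by allowing the three factors to be different fields.

\begin{lemma}\label{Lem:trilinear}
We have $\|\cN(\cG f_1,\cG f_2,\cG f_3)\|_\cZ\lesssim\|f_1\|_\cZ\|f_2\|_\cZ\|f_3\|_\cZ$.
\end{lemma}
\begin{proof}
Normalise so that $\|f_i\|_\cZ=1$, and let $\psi$ stand for any of the $\cG f_i$. The bracket $[\cdot,\cdot]$ pairs a $+$ component with a $-$ component, and $\cC$ exchanges the two. So each term of $\cN_+$ is a product of one $+$ component and two $-$ components, some of them conjugated. The coefficients are independent of $t$ and bounded together with their angular derivatives.

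Let $n\le N$ and apply up to $n$ time or angular derivatives. At most one factor receives more than $\lfloor N/2\rfloor$ of them. Since $N\ge21$, we have $\lfloor N/2\rfloor+2\le n_0$. By Lemma \ref{Lem:norms} and the embedding $H^2(S^2)\subset L^\infty(S^2)$,
\[
|\cN_+|_n\lesssim|\psi_-|_{n_0}\big(|\psi_+|_n|\psi_-|_{n_0}+|\psi_+|_{n_0}|\psi_-|_n\big).
\]
Let $B$ be $D_0$ or one of the $B_{UV}$. Write $\mathsf E_\pm$ and $\mathsf X_\pm$ for bounds on the $\pm$ parts of the $E_n(B)$ and $X_{n_0}(B)$ norms of the three fields. The bracket above has $L^2(B)$ norm at most $\mathsf E_+\mathsf X_-+\mathsf X_+\mathsf E_-$. Placing the first factor in $L^2_vL^\infty_u$, and arguing symmetrically for $\cN_-$, we obtain
\begin{equation}\label{eq:null}
\|\cN\|_{E_n^*(B)}\lesssim(\mathsf X_++\mathsf X_-)(\mathsf E_+\mathsf X_-+\mathsf X_+\mathsf E_-).
\end{equation}
With $n=N$ and $B=D_0$, Proposition \ref{Prop:linear} gives $\|\cN\|_{E_N^*}\lesssim1$.

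Now take $n=N-1$ and $B=B_{UV}$, and put $T=\max(U,V)$ and $W=\min(U,V)$. By \eqref{eq:c} and \eqref{eq:d},
\begin{align*}
\mathsf E_+&\lesssim(W/U)^{1/2},&\mathsf X_+&\lesssim U^{-1/2}\ell(W)^8,\\
\mathsf E_-&\lesssim(W/V)^{1/2},&\mathsf X_-&\lesssim V^{-1/2}\ell(W)^8 .
\end{align*}
Since $UV=TW$, estimate \eqref{eq:null} becomes
\[
\|\cN\|_{E^*_{N-1}(B_{UV})}\lesssim T^{-1/2}W^{-1/2}\ell(W)^{16}.
\]
This is summable in $W$, so $\|\cN\|_{E^*_{N-1}(t\in I_T)}\lesssim T^{-1/2}$.
\end{proof}

\subsection{Completing the argument}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
Let $\psi$ be the maximal smooth solution from subsection \ref{SS:regular}, defined for $0\le\tau<\tau_*$, with $\tau_*>3$. For $\tau\le2$, all the claimed bounds follow from the local theory.

\step{Step 1: Reduction to a forward problem.}
Let $\zeta(\tau)$ be smooth, equal to $0$ for $\tau\le1$ and to $1$ for $\tau\ge2$. Then
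\begin{equation}\label{eq:forward}
P(\zeta\psi)=\cN(\zeta\psi)+f_0,
\end{equation}
where $f_0$ is smooth and supported in $\{1\le\tau\le2\}\subset D_0$. In \eqref{eq:regular}, the corresponding source is
\[
\dot\zeta(\beta^{-1}+a\sin\theta\,\sigma_2)\varphi+(\zeta-\zeta^3)\cN(\varphi).
\]
Its $|\cdot|_N$ norm is $O(\epsilon)$, by the local $H^{N+1}$ bound and the Sobolev inequality in $z$. Hence $|f_{0,\pm}|_N\lesssim\epsilon b\alpha_\mp$.

On the part of the support where $x\le0$, we have $0\le v\le2$ and
\[
|f_{0,+}|_N\lesssim\epsilon(1+u)^{-1},\qquad|f_{0,-}|_N\lesssim\epsilon(1+u)^{-2}.
\]
The part where $x\ge0$ is symmetric. It follows that $\|f_0\|_\cZ\lesssim\epsilon$.

\step{Step 2: Contraction.}
Let $\cZ$ be the completion of the space of smooth $f$ supported in $D_0$ with $\|f\|_\cZ<\infty$. Proposition \ref{Prop:linear} and Lemma \ref{Lem:trilinear} extend to $\cZ$ by continuity. For small $\epsilon$, the map $f\mapsto f_0+\cN(\cG f)$ is a contraction on a ball of radius $C\epsilon$. Let $f$ be its fixed point and $\tilde\psi=\cG f$.

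Then $\tilde\psi$ solves \eqref{eq:forward} on the whole exterior, and it obeys the bounds of Proposition \ref{Prop:linear} multiplied by $C\epsilon$. By \eqref{eq:d} and the Sobolev inequality in $t$ and on $S^2$,
\[
|\tilde\psi_+|\lesssim\epsilon(1+u)^{-1/2}\ell(u)^8,\qquad|\tilde\psi_-|\lesssim\epsilon(1+v)^{-1/2}\ell(v)^8 .
\]
By the equation, $\tilde\psi$ is also locally in $H^1$. On each compact set $D_0\cap\{t\le t_1,\ \tau\le\tau_1\}$ with $\tau_1<\tau_*$, the difference $\delta=\tilde\psi-\zeta\psi$ satisfies $|P\delta|\le C|\delta|$. So \eqref{eq:charge} and Gronwall's inequality give $\tilde\psi=\zeta\psi$ for $\tau<\tau_*$. This proves the bounds on $F_N$, $F_{N-5}$ and $\psi$ in that range.

\step{Step 3: The regular field.}
Consider $x\le0$, where $|\varphi_-|\eqsim|\psi_-|$, $|\varphi_+|\eqsim b^{-1}|\psi_+|$ and $v\le\tau$. Only $\varphi_+$ remains to be estimated. The space $H^2(S^2)$ is an algebra. So along a line $t-x=\text{const}$, the $+$ component of \eqref{eq:forward} gives
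\[
\frac{\di}{\di t}\|\tilde\psi_+\|_{H^2}\lesssim\epsilon b\,\mathbf 1_{\{0\le v\le2\}}+b|\tilde\psi_-|_3+|\tilde\psi_-|_2^2\,\|\tilde\psi_+\|_{H^2}.
\]
Along this line $\di v/\di t\eqsim1$. By Lemma \ref{Lem:weights}, the values of $b$ at earlier points of the line are $O(b(x))$. By \eqref{eq:d} for $\tilde\psi_-$,
\[
\int_0^\infty\sup_u|\tilde\psi_-|_2^2\,\di v'\lesssim\epsilon^2,\qquad\int_0^v\sup_u|\tilde\psi_-|_3\,\di v'\lesssim\epsilon\,\ell(v)^9 .
\]
Gronwall's inequality gives $\|\tilde\psi_+\|_{H^2}\lesssim\epsilon b\,\ell(v)^9$. The region $x\ge0$ is treated in the same way.

Thus $|\varphi|\lesssim\epsilon\,\ell(\tau)^9$ for $\tau<\tau_*$. The continuation criterion now gives $\tau_*=\infty$.
\end{proof}

\appendix
\section{The azimuthal instability on extremal Kerr}

Here we prove Theorem \ref{Thm:sharp}. Take $a=1$ and $e=0$, so that $\sqrt\Delta=r-1$ and $\Omega_H=\frac12$. The case $a=-1$ follows by reflection. In this appendix, constants may depend on the azimuthal number $m$ fixed below.

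\step{Step 1: A mode that meets no barrier.}
Let $m>0$ and $\omega_0=m/2$. At $\omega=\omega_0$, the operator $A$ acts on $+$ components as
\[
\p_\theta+\tfrac12\cot\theta-m\big(\tfrac1{\sin\theta}-\tfrac12\sin\theta\big).
\]
A fixed trial function supported near the equator shows that the smallest $\lambda$ is at most $0.7m$ when $m$ is large. Fix such an $m$. The eigenvalue $\lambda^2$ of the Sturm--Liouville problem for $-A^2$ on $+$ components is simple. So $\lambda$ and $\mathbf e_\pm$ can be taken to depend continuously on $\omega$.

For $\omega=\omega_0+\xi$, with $\xi>0$ small, we have $\lambda\le\frac34m$ and
\[
\kappa=\omega(r+1)+\frac{2\xi}{r-1}\ge m .
\]
Thus $q\ge\frac43$ and $\frac17\le\rho\le1$ on all of $\R$. By Lemma \ref{Lem:shape}, $\rho$ has total variation at most $2$. Where $\ff=0$, \eqref{eq:J} gives $|J'|\le7|\rho'|J$. Hence all values of $|R|$ on a source-free interval are comparable, uniformly in $\xi$.

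\step{Step 2: The source.}
Let $\psi=\cG g$, with
\[
g=\vartheta(t)\,e^{-i\omega_0t}\,\zeta(x)\,\mathbf e_-(\omega_0).
\]
Here $\vartheta\in C_c^\infty((1,2))$ and $\zeta\in C_c^\infty((0,\eta))$ are nonnegative with integral $1$, and $\eta$ is small. By \eqref{eq:regular}, $\varphi$ is smooth up to the horizon and null infinity, and $P\psi=0$ for $\tau\ge2$. A time translate of $\psi$ will be the required solution.

By Proposition \ref{Prop:linear}, $\|\psi\|_{LE_{n_0}}<\infty$. So the Fourier transform of $\psi$ in $t$ exists and satisfies \eqref{eq:ODE} for almost every $\omega$. The source is $\ff_+=0$, $\ff_-=(1+o(1))\zeta$ as $\xi\to0$.

Suppose that $\int_0^\infty F_0\,\di\tau<\infty$. By \eqref{eq:Fn} and Plancherel's theorem, for small $\xi_0>0$,
\begin{equation}\label{eq:finite}
\int_0^{\xi_0}\Big(\|R_+\|_{L^2(x<0)}^2+\|R_-\|^2_{L^2(x>0)}\Big)\di\xi<\infty .
\end{equation}
The flux $|R_+|^2-|R_-|^2$ is constant for $x\ge\eta$. For almost every $\xi$ we have $R_-\in L^2(x>0)$, so this constant is nonnegative. On the other hand, \eqref{eq:ODE} gives
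\[
R(\eta)=R(0)-\big(0,1+o(1)\big)+O\big(\eta(1+|R(0)|)\big).
\]
If $\eta$ and $\xi_0$ are small enough, these two facts force $|R(0)|\gtrsim1$.

\step{Step 3: The charge is not integrable.}
On $I=[-2/\xi,-1/\xi]$ we have $r-1\eqsim\xi$, so $\mu\eqsim\xi$ and $|k|\lesssim\xi$. Step 1 gives $|R|\eqsim|R(0)|$ there. On $I$, the first identity in \eqref{eq:p} reads
\[
\big(\Re(\bar R_+R_-)\big)'=\mu|R|^2+2k\Im(\bar R_+R_-).
\]
Multiply by a cutoff at scale $1/\xi$ supported in $I$, and integrate by parts. This gives
\[
|R(0)|^2\lesssim\xi\int_I|R_+||R|\,\di x\lesssim\xi^{1/2}\|R_+\|_{L^2(I)}|R(0)| .
\]
So $\|R_+\|^2_{L^2(x<0)}\gtrsim1/\xi$ for almost every small $\xi$, which contradicts \eqref{eq:finite}. Therefore $\int_0^\infty F_0\,\di\tau=\infty$.

\step{Step 4: The regular field does not decay polynomially.}
Suppose that $|\varphi|\lesssim\tau^{-\gamma}$ for some $\gamma\in(0,1)$. We estimate $\int_{I_T}F_0\,\di\tau$ using \eqref{eq:Fn}. By \eqref{eq:d}, the region $|x|\le T^{1-\gamma}$ contributes $O(T^{1-\gamma}\,T^{-1}\ell(T)^{16})$. Since $b\lesssim|x|^{-1}$, the remaining region contributes $O(T\cdot T^{-2\gamma}\,T^{-1+\gamma})$. Both bounds are summable over dyadic $T$, contradicting Step 3. \qed

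\end{document}
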